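\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cell}{\mathfrak{c}}
\newcommand{\Bp}{\mathbf{B}_+}
\newcommand{\Bm}{\mathbf{B}_-}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\vol}{vol}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title[Non-polyhedral global Okounkov bodies]
{Mori dream spaces without polyhedral global Okounkov bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth projective Mori dream spaces, of dimension seven and of every
dimension at least nine, whose global Okounkov body fails to be polyhedral for
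\emph{every} admissible flag. This gives a negative answer to the question of
Lazarsfeld and Musta\c{t}\u{a} on Mori dream spaces.

The examples are very general hypersurfaces in products. Nori's connectivity theorem
attaches a quadratic form to each curve on such a hypersurface, and a cubic form to
each surface. We show that a polyhedral global Okounkov body would force one of these
cubic forms to be more degenerate than the ambient space allows.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. An admissible flag
$X_\bullet$ of subvarieties of $X$ determines a closed convex cone
\begin{align*}
\Delta_{X_\bullet}(X) \subseteq \R^n \times N^1(X)_\R,
\end{align*}
the \emph{global Okounkov body}, whose fibre over a big class $D$ is a convex body of
volume $\vol(D)/n!$ (\cite{Ok96}, \cite{KK12}, \cite{LM09}). We ask whether the flag
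can be chosen so that this cone is polyhedral. When it can, one finite system of linear
inequalities governs the growth of all complete linear series on $X$.

This matters in particular for representation theory. Sepp\"anen (\cite{Se14})
expresses the asymptotic branching multiplicities of a pair of semisimple groups as
volumes of fibres of the global Okounkov body of a GIT quotient, which is a Mori dream
space. He then asks for a flag making this cone rational polyhedral, and suggests that
the chamber structure of Mori dream spaces might supply one, perhaps for all such
spaces. The general question is due to Lazarsfeld and Musta\c{t}\u{a}
(\cite[Problem 7.1]{LM09}):
\begin{quote}
\emph{Does every smooth Mori dream space admit an admissible flag whose global
Okounkov body is a rational polyhedral cone?}
\end{quote}
We prove that the answer is no, even if rationality is not required.

\begin{thm} \label{T: main}
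Let $n=7$ or $n \geq 9$. There is a smooth projective fourfold $M$ of Picard number
three such that a very general hypersurface
\begin{align*}
X \subseteq M \times M \times \PP^{n-7}
\end{align*}
of sufficiently high degree has the following properties.\\

\noindent (i) $X$ is a smooth Mori dream space of dimension $n$.\\

\noindent (ii) For every admissible flag $X_\bullet$ on $X$, the cone
$\Delta_{X_\bullet}(X)$ is not polyhedral. More precisely, its part lying over the nef
cone of $X$ is not polyhedral.
\end{thm}

The difficulty is that the members of a flag are arbitrary subvarieties, about whose
Picard groups and effective cones nothing is known. Nori's connectivity theorem
(\cite{No93}) gives some control over all of them at once. It lifts the class of a
cycle on $X$ to a homology class on the ambient space, as if the cycle were cut out by
one of dimension one higher. In this way every curve on $X$ defines a quadratic form on
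$N^1(X)_\R$, and every surface a cubic form.

Given a flag, one of the two projections $X \to M \times \PP^{n-7}$ exhibits some
member of the flag as a family of surfaces, and the next member as a family of curves.
We subtract multiples of the second member from an ample class and follow the Zariski
decomposition on the first. If the global Okounkov body is polyhedral, every wall that
we cross adds the square of a linear form to the quadratic form of the curve, and the
resulting sum has rank at most two. It follows that the cubic form of the surface
depends on at most two variables. The fourfold $M$ is chosen so that no surface in a
fibre has this property.\\

We now recall what was known. For a single ample class there is always a flag whose
Okounkov body is a simplex (\cite{AKL14}), so the problem is a global one. Polyhedral
global bodies exist for toric varieties (\cite{LM09}), projectivized toric bundles of
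rank two (\cite{Go11}), rational $T$-varieties of complexity one (\cite{Pe11}),
surfaces with rational polyhedral effective cone (\cite{SS14a}), and Bott--Samelson
varieties (\cite{SS14b}). Sufficient conditions on a flag in a Mori dream space are
given in \cite{Oka10} and \cite{SS14b}. The closest negative result is that of
K\"uronya, Lozovanu and Maclean (\cite{KLM12}), who found \emph{particular} flags on
Mori dream spaces with non-polyhedral Okounkov bodies.

The preprint \cite{PU16} announces an affirmative answer to the above question, using
flags on a birational model of $X$. Theorem \ref{T: main} shows that the answer is
negative for flags on $X$, which is how the question is posed. We make no claim about
flags on blow-ups. Our examples are of general type, and the question stays open for
Fano varieties and for the quotients of \cite{Se14}. For the latter, the theorem shows
that a positive answer cannot follow from the Mori dream property alone.\\

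The paper is organized as follows. Section 2 contains two lemmas on Okounkov bodies.
In Section 3 we construct $M$ and $X$, and in Section 4 the quadratic and cubic forms.
Section 5 studies Zariski decompositions along a flag with polyhedral global body.
Section 6 is a lemma on N\'eron--Tate heights, needed for one degenerate case. The
proof of Theorem \ref{T: main} is completed in Section 7.

\section{Preliminaries}

We work over $\C$, and $\equiv$ denotes numerical equivalence. Pull-backs of divisor
classes are often denoted by the same letter as the class itself. We index flags by
dimension: an \emph{admissible flag} is a chain of irreducible subvarieties
\begin{align*}
X=X_n \supseteq X_{n-1} \supseteq \cdots \supseteq X_1 \supseteq X_0=\{p\},
\qquad \dim X_j=j,
\end{align*}
all nonsingular at $p$. They need not be normal. The successive orders of vanishing of
a section $s$ form a vector $\nu(s)=(\nu_1(s),\ldots,\nu_n(s))$. The Okounkov body
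$\Delta(D)$ of a big divisor is the closure of the set of all $\nu(s)/k$ with
$0 \neq s \in H^0(X,kD)$. It depends only on the numerical class of $D$, and it varies
continuously on the big cone (\cite{LM09}).

\begin{lemma} \label{L: restrict}
Let $D$ be an ample $\Q$-divisor on $X$. Let $f: Y \to X_d$ be a resolution which is
an isomorphism over a neighbourhood of $p$, and equip $Y$ with the flag of strict
transforms. Then $\Delta(f^*D)=\{x \in \R^d \mid (0,x) \in \Delta(D)\}$.
\end{lemma}

\begin{proof}
We may assume that $D$ is integral. Let $\Delta_j$ be the Okounkov body of $D|_{X_j}$.
We have $\Delta_d \subseteq \Delta(f^*D)$, and these convex bodies have the same
volume, so they agree. It therefore suffices to show that
$\Delta_{j-1}=\{x \mid (0,x) \in \Delta_j\}$. The inclusion $\subseteq$ follows from
Serre vanishing.

For the converse, choose three sections $g,h,c$ of positive multiples of $D$ on $X_j$.
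The section $g$ is a local equation of $X_{j-1}$ at $p$. The section $h$ does not
vanish at $p$, and satisfies $\mathrm{div}(h) \geq \mathrm{div}(g)-X_{j-1}$ on the
normalization of $X_j$. The section $c$ lies in the conductor and does not vanish at
$p$. If $s \in H^0(X_j,kD)$ and $a=\nu_1(s)$, then $ch^as/g^a$ is a regular section of
$k'D$ with $k'=k+O(a+1)$. Its restriction to $X_{j-1}$ has value
$(\nu_2(s),\ldots,\nu_j(s))$. A point $(0,x) \in \Delta_j$ is a limit of vectors
$\nu(s)/k$ with $k \to \infty$. Along such a sequence $k'/k \to 1$, so
$x \in \Delta_{j-1}$.
\end{proof}

Let $\xi$ be a big class on a smooth projective variety $Y$. For a divisorial
valuation $w$, put
\begin{align*}
\sigma_w(\xi):=\inf\{w(G) \mid G \equiv \xi \mbox{ an effective $\R$-divisor}\}.
\end{align*}
This function is continuous, homogeneous and subadditive on the big cone, and it
vanishes on nef classes. The \emph{negative part} of $\xi$ is the finite sum
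$N=\sum_\Gamma \sigma_\Gamma(\xi)\Gamma$ over the prime divisors of $Y$. The
\emph{positive part} $P=\xi-N$ is big, and its restriction to every prime divisor is
pseudo-effective (\cite[Ch. III]{Na04}). Every effective divisor in the class $\xi$
contains $N$, so $\sigma_w(P)=\sigma_w(\xi)-w(N)$.

We write $\Bp$ and $\Bm$ for the augmented and restricted base loci. By
\cite[Theorem B and \S 1]{ELMNP}, $\sigma_w(\xi)>0$ if and only if the centre of $w$
lies in $\Bm(\xi)$. Moreover, $\Bp(\xi+O) \subseteq \Bm(\xi)$ for $O$ ample, and
$\Bp(\xi') \subseteq \Bp(\xi)$ for $\xi'$ close to $\xi$. Finally, by
\cite[Theorem A]{FKL16}, an effective divisor $E$ with $\vol(\xi-E)=\vol(\xi)$
satisfies $E \leq N$.

\begin{lemma} \label{L: additive}
Let $\xi,\xi'$ be big $\Q$-divisors on $Y$, and suppose that
$\Delta(\xi+\xi')=\Delta(\xi)+\Delta(\xi')$ for some admissible flag. Then
$\sigma_w(\xi+\xi')=\sigma_w(\xi)+\sigma_w(\xi')$ for every divisorial valuation $w$.
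\end{lemma}

\begin{proof}
Let $w$ be the order of vanishing along a prime divisor $\Gamma$ on a smooth model
$Y'$ of $Y$. Let $a$ be a rational number with
$0 \leq a \leq \sigma_w(\xi)+\sigma_w(\xi')$. The spaces
$H^0(Y',k(\xi+\xi'-a\Gamma))$ form a graded linear series on $Y$ which contains all
products of a section of $k\xi$ and a section of $k\xi'$. Its Okounkov body thus
contains $\Delta(\xi)+\Delta(\xi')=\Delta(\xi+\xi')$. Hence
$\vol(\xi+\xi'-a\Gamma)=\vol(\xi+\xi')$, which gives $a \leq \sigma_w(\xi+\xi')$. The
opposite inequality is subadditivity.
\end{proof}

\section{A Mori dream space hypersurface}

The fourfold $M$ will be a smooth cover, of the kind introduced by Kawamata, of a toric
variety on which any two invariant divisors meet.

\begin{prop} \label{P: M}
There is a smooth projective fourfold $M$ with the following properties.\\

\noindent (i) $H^1(M,\Q)=0$, and $H^2(M,\Q)=\Pic(M)_\Q$ has dimension three.\\

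\noindent (ii) For all nonzero $A_1,A_2 \in N^1(M)_\R$ there are
$A_3,A_4 \in N^1(M)_\R$ with $A_1A_2A_3A_4 \neq 0$.\\

\noindent (iii) There is an affine variety $\overline{M}$ with an action of a torus
$\mathbb{T}$, and an invariant open subset $\widehat{M}$ whose complement has
codimension at least three, such that $\widehat{M}$ is a principal $\mathbb{T}$-bundle
over $M$. This bundle identifies the rational characters of $\mathbb{T}$ with
$\Pic(M)_\Q$.
\end{prop}

\begin{proof}
Take a cyclic $4$-polytope with seven rational vertices and with the origin in its
interior. It is simplicial, and any two vertices span an edge. Let $Z$ be the
projective toric fourfold defined by the cones over its faces, in the lattice generated
by the vertices. Then $Z=\widehat{Z}/\mathbb{T}$, where $\widehat{Z} \subseteq \C^7$
consists of the points whose vanishing coordinates form a face, and where the torus
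$\mathbb{T}$ has character lattice $\Lambda \cong \Z^3$. The complement of
$\widehat{Z}$ has codimension at least three.

The ring $H^*(Z,\Q)$ satisfies Poincar\'e duality and is the quotient of
$\mathrm{Sym}(\Lambda_\Q)$ by the monomials attached to non-faces
(\cite[\S 12.4]{CLS11}). These have degree at least three, so
$H^4(Z,\R)=\mathrm{Sym}^2(\Lambda_\R)$. A product of two nonzero divisor classes is
therefore nonzero, and (ii) holds on $Z$.

Choose a basis of $\Lambda$ consisting of ample classes, and let
$\chi_1,\ldots,\chi_{15}$ list each basis element five times. Choose $e \geq 2$ so that
every $e\chi_j$ is the class of a very ample line bundle on $Z$. Let $f_j$ be a general
polynomial on $\C^7$ of weight $e\chi_j$. The divisors $\{f_j=0\}$ on $\widehat{Z}$ are
smooth with normal crossings, and no five of them meet. Put
\begin{align*}
\overline{M}:=\{(x,z) \in \C^7 \times \C^{15} \mid z_j^e=f_j(x) \mbox{ for all } j\},
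\end{align*}
where $z_j$ has weight $\chi_j$, and let $\widehat{M}$ be the preimage of
$\widehat{Z}$. Then $\widehat{M}$ is smooth. Its complement has codimension at least
three, since $\overline{M}$ is finite and flat over $\C^7$. At most four of the $z_j$
vanish at a point of $\widehat{M}$, so $\mathbb{T}$ acts freely. The quotient
$M:=\widehat{M}/\mathbb{T}$ is thus smooth and finite over $Z$, and $Z=M/\mu_e^{15}$.

The $j$-th factor $\mu_e$ fixes the smooth ample divisor $\{z_j=0\}$ of $M$ pointwise.
By the Lefschetz hyperplane theorem it acts trivially on $H^i(M,\Q)$ for $i \leq 3$.
Hence $H^i(M,\Q)=H^i(Z,\Q)$ for $i \leq 3$. In particular $M$ is connected, and all
the claims follow.
\end{proof}

From now on we put
\begin{align*}
V:=M \times \PP^{n-7}, \qquad W:=M \times V,
\end{align*}
so that $\dim W=n+1$. The next statement is of the same type as the Lefschetz theorems
for Mori dream spaces in \cite{Jo11} and \cite{AL12}.

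\begin{prop} \label{P: MDS}
Every smooth ample divisor $X \subseteq W$ is a Mori dream space, and
$N^1(X)_\R=N^1(W)_\R$.
\end{prop}

\begin{proof}
By the Lefschetz theorem, $H^1(X,\Q)=0$ and $\Pic(X)_\Q=\Pic(W)_\Q$. Since
$n-7 \neq 1$, property (iii) above also holds for $W$; let
$\widehat{W} \subseteq \overline{W}$ be the corresponding varieties. Let $\widehat{X}$
be the preimage of $X$ in $\widehat{W}$, and $\overline{X}$ its closure in
$\overline{W}$. The variety $\widehat{X}$ is smooth, and its complement in
$\overline{X}$ has codimension at least two. So $\mathcal{O}(\widehat{X})$ is the
coordinate ring of the normalization of $\overline{X}$, and is finitely generated. Its
weight decomposition shows that it is a Cox ring of $X$. Hence $X$ is a Mori dream
space by \cite[Prop. 2.9]{HK00}.
\end{proof}

\section{Lifting cycle classes to the ambient space}

We use the following theorem (\cite{No93}; see also \cite[Theorem 8.1]{Vo03}).

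\begin{thm}[Nori] \label{T: Nori}
Let $L$ be a sufficiently large multiple of a fixed very ample class on $W$, and let
$U \subseteq |L|$ be the set of smooth members. For a smooth morphism $U' \to U$, let
$\mathcal{X}_{U'} \subseteq W \times U'$ be the induced family of hypersurfaces. Then
\begin{align*}
H^i(W \times U',\Q) \rightarrow H^i(\mathcal{X}_{U'},\Q)
\end{align*}
is bijective for $i<2n$ and injective for $i=2n$.
\end{thm}

Fix such an $L$. Fix also a countable algebraically closed field $k_0 \subseteq \C$
over which $W$ and its line bundles are defined. For the rest of the paper, $X$ is a
member of $U$ which lies on no proper subvariety of $U$ defined over $k_0$. We
abbreviate $N^1:=N^1(X)_\R=N^1(W)_\R$. The following construction repeats the argument
by which Nori detects cycles that are not algebraically trivial.

\begin{prop} \label{P: rho}
There are linear maps $\rho: \CH^i(X)_\Q \to H^{2i}(W,\Q)$, for $i \leq n-1$, such that
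the following hold for every $A \in \Pic(W)$.\\

\noindent (i) The restriction of $\rho(z)$ to $X$ is the cohomology class of $z$.\\

\noindent (ii) If $i \leq n-2$, then $\rho(A \cdot z)=A\,\rho(z)$.\\

\noindent (iii) If $z$ is a one-cycle and $A \cdot z=0$ in $\CH_0(X)_\Q$, then
$A\,\rho(z)=0$.\\

\noindent (iv) If $z$ is algebraically equivalent to zero, then $\rho(z)=0$.
\end{prop}

\begin{proof}
Every cycle, and every rational equivalence, on $X$ is defined over a finitely
generated extension of $k_0(U)$ inside $\C$. It therefore spreads out over
$\mathcal{X}_{U'}$ for some $k_0$-variety $U'$ which is smooth over $U$. The variety
$U'$ stays connected over $\C$, and it has a complex point with fibre $X$. By Theorem
\ref{T: Nori}, the class of a spread of $z$ is the restriction of a unique
$\alpha \in H^{2i}(W \times U',\Q)$. Let $\rho(z)$ be the restriction of $\alpha$ to a
slice $W \times \{u\}$; it does not depend on $u$. Two spreads become rationally
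equivalent over a common base $U''$, so $\rho$ is well defined.

Properties (i) and (ii) are clear. In (iii) we may choose $U'$ so that $A\alpha$
restricts to zero in $H^{2n}(\mathcal{X}_{U'},\Q)$. Then $A\alpha=0$ by injectivity.
For (iv), let $z$ be the difference of two members of a family of cycles parametrized
by a smooth connected curve. Spread out the curve to a smooth family $U'' \to U'$ with
connected fibres, and lift the class of the family of cycles to $W \times U''$. The
lift has the same restriction to all slices, so $\rho$ takes the same value on the two
members.
\end{proof}

We extend $\rho$ to real coefficients. For a one-cycle $z$ on $X$, we define a
symmetric bilinear form on $N^1$ by
\begin{align*}
q_z(A,A'):=\int_W \rho(z)\,A\,A'.
\end{align*}
By (i), we have $q_z(A,L)=A \cdot z$. Suppose that $z$ is the image of a product of
divisors on a smooth projective variety mapping to $X$. Then, by (iv), $q_z$ depends
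only on the numerical classes of these divisors.

Let $\varphi: X \to V$ be the projection, and let $H$ be the pull-back of a very ample
class on $V$. Members of $|H|$ will always be pulled back from $V$. A cycle on $X$, or
on a variety mapping to $X$, is \emph{vertical} if it is supported in finitely many
fibres over $V$.

\begin{lemma} \label{L: q}
(i) If $z$ is a vertical one-cycle, then $q_z(H,\cdot)=0$.\\

\noindent (ii) If $z$ is effective and $q_z$ has rank at most one, then $q_z$ is
positive semidefinite.\\

\noindent (iii) Let $g: \Gamma \to X$ be a morphism from a smooth projective variety of
dimension $e \geq 2$, whose image in $V$ has dimension $e-1$. Let $G$ be a
pseudo-effective class on $\Gamma$ with $G \cdot H^{e-1}=0$. Then the one-cycle
$z=g_*(G \cdot H^{e-2})$ satisfies $q_z(H,\cdot)=0$.
\end{lemma}

\begin{proof}
Part (i) follows from Proposition \ref{P: rho} (iii). In (ii), either $z=0$, or
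$q_z(L,L)=L \cdot z>0$.

For (iii), cut $\Gamma$ with $e-2$ very general members of $|H|$. We obtain a smooth
irreducible surface, fibred over a curve, on which $G$ is pseudo-effective and
orthogonal to the nef class $H$. Both parts of the Zariski decomposition of $G$ are then
orthogonal to $H$. So the negative part is vertical, and the positive part is
numerically a multiple of $H$ by the Hodge index theorem. Now apply (i).
\end{proof}

The next lemma is the reason for our choice of $M$. We regard $N^1(M)_\R$ as a
three-dimensional subspace of $N^1$, by means of the first factor of $W=M \times V$.

\begin{lemma} \label{L: cubic}
Let $\Xi$ be a nonzero effective vertical two-cycle on $X$. Then
$q_{A \cdot \Xi} \neq 0$ for every nonzero $A \in N^1(M)_\R$.
\end{lemma}

\begin{proof}
Write $L=L_M+L_V$, with summands pulled back from $M$ and $V$. Since $\Xi$ is vertical,
$L_V \cdot \Xi=0$ in $\CH_1(X)$, so $L_V\,\rho(\Xi)=0$. The class $\rho(\Xi)$ has
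homological degree six. Its push-forward to $M$ is therefore a class
$A_1 \in H^2(M,\Q)=\Pic(M)_\Q$. This class is nonzero, because
\begin{align*}
A_1L_M^3=\int_W \rho(\Xi)\,L_M^3=\int_W \rho(\Xi)\,L\,L_M^2=L_M^2 \cdot \Xi>0.
\end{align*}
For $A',A'' \in N^1(M)_\R$ we have $q_{A \cdot \Xi}(A',A'')=A_1AA'A''$. The claim now
follows from Proposition \ref{P: M} (ii).
\end{proof}

\section{Zariski decompositions along a polyhedral flag}

In this section and in Section 7 we assume, for a contradiction, that $X_\bullet$ is an
admissible flag for which the part of $\Delta_{X_\bullet}(X)$ over the nef cone is
polyhedral.

No curve in $W$ is contracted by both projections $W \to M \times \PP^{n-7}$. By
symmetry we may assume that $\varphi(X_1)$ is a curve. Put
\begin{align*}
r_j:=j-\dim \varphi(X_j).
\end{align*}
Then $r_1=0$, $r_n=3$ and $r_j \leq r_{j-1}+1$. Let $m$ be the smallest index with
$r_m=2$. We have $m \geq 3$, $r_{m-1}=1$, and $r_j \leq 1$ for $j<m$. When $r_j=1$, we
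write $Q_j$ for the form $q_z$ of the effective one-cycle $z=X_j \cdot H^{j-1}$. The
goal of this section is to show that $Q_{m-1}$ is positive semidefinite, and to describe
the Zariski decompositions on $X_m$.

Fix $d \leq m$ with $r_d \geq 1$. Let $f: Y \to X_d$ be a resolution as in Lemma
\ref{L: restrict}, let $\pi:=\varphi \circ f$, and let $C \subseteq Y$ be the strict
transform of $X_{d-1}$. For an ample class $A \in N^1$, put
\begin{align*}
\mu(A):=\sup\{t \mid A-tC \mbox{ is big on } Y\}, \qquad
\mu_\infty(A):=\lim_{c \to \infty}\mu(A+cH).
\end{align*}
Let $\Omega \subseteq N^1 \oplus \R$ be the open cone of pairs $(A,t)$ with $A$ ample
and $0<t<\mu(A)$.

\begin{lemma} \label{L: cells}
(i) The function $\mu$ is the minimum of finitely many linear forms. If $\mu_\infty$ is
finite, it is the minimum of those forms which vanish on $H$, and
$\mu_\infty(A)=\mu(A+cH)$ for large $c$.\\

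\noindent (ii) There is a finite set of hyperplanes in $N^1 \oplus \R$, including those
that bound $\Omega$, with the following property. On every component of their complement
which lies in $\Omega$, the function $(A,t) \mapsto \sigma_w(A-tC)$ is linear for every
divisorial valuation $w$.
\end{lemma}

\begin{proof}
By Lemma \ref{L: restrict} and continuity, the Okounkov bodies $\Delta(A)$ on $Y$, for
$A$ ample on $X$, are the fibres of a polyhedral cone. The divisor $C$ does not lie in
$\Bp(f^*A)$. Hence $\mu(A)$ is the maximum of $x_1$ on $\Delta(A)$, and
$\Delta(A-tC)$ is the translate of $\Delta(A) \cap \{x_1 \geq t\}$ by
$(-t,0,\ldots,0)$ (\cite[Theorem 4.26]{LM09}). So $\mu$ is a minimum of finitely many
linear forms. They are nonnegative on the ample cone, hence on $H$, and (i) follows.

The bodies $\Delta(A-tC)$, for $(A,t) \in \Omega$, are again the fibres of a polyhedral
cone. Choose hyperplanes which cut out the projections of all its faces. On a component
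of their complement the fibres have a constant normal fan, and their vertices depend
linearly on $(A,t)$. The fibres are therefore additive there (compare \cite{SaS16}).
Lemma \ref{L: additive} and the continuity of $\sigma_w$ give (ii).
\end{proof}

\begin{lemma} \label{L: curve}
If $r_d=1$ and $r_{d-1}=0$, then $Q_d$ is positive semidefinite.
\end{lemma}

\begin{proof}
Here the generic fibre of $\pi$ is a curve, and $C$ has positive degree on it. The class
$A-tC+cH$ is big for large $c$ exactly when $A-tC$ has positive degree on this curve.
Thus
\begin{align*}
\mu_\infty(A)=\frac{A \cdot H^{d-1}}{C \cdot H^{d-1}}.
\end{align*}
By Lemma \ref{L: cells} (i), the class $A+cH-\mu_\infty(A)C$ is pseudo-effective for
some $c$, and it has degree zero on the generic fibre. Lemma \ref{L: q} (i) and (iii)
give
\begin{align*}
Q_d(A,\cdot)=\mu_\infty(A)\,q_z(H,\cdot), \qquad z=f_*(C \cdot H^{d-2}),
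\end{align*}
for all ample $A$. So $Q_d$ has rank at most one, and Lemma \ref{L: q} (ii) applies.
\end{proof}

From now on we assume that $r_{d-1}=1$. Then $d \geq 3$, and $B:=\pi(C)$ has dimension
$d-2$. There are two cases.\\

\noindent \emph{Case I: $d=m$.} Then $\pi(Y)=B$, and the general fibre of $\pi$ has
dimension two. The function $\mu_\infty$ is finite, since a pseudo-effective class has
nonnegative degree against $L \cdot H^{d-2}$.\\

\noindent \emph{Case II: $d<m$.} Then $\dim \pi(Y)=d-1$. The class $kH-C$ is effective
for large $k$, so $\mu_\infty=\infty$.\\

For divisor classes $G,G'$ on $Y$ we put
\begin{align*}
(G,G')&:=G \cdot G' \cdot H^{d-2}, \\
q_G&:=q_{f_*(G \cdot H^{d-2})}, \\
\langle G,G' \rangle&:=q_{f_*(G \cdot G' \cdot H^{d-3})}(H,\cdot).
\end{align*}
The last expression is symmetric and bilinear in $G$ and $G'$, and its values are linear
forms on $N^1$. Proposition \ref{P: rho} gives
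\begin{align}
\langle G,G' \rangle(L)=(G,G'), \qquad
\langle G,A \rangle=q_G(A,\cdot) \quad \mbox{for } A \in N^1.
\label{E: pairing}
\end{align}
Note that $q_C=Q_{d-1}$, and that $q_H=Q_d$ in Case II.

Let $Y_\eta$ be the fibre of $\pi$ over the generic point $\eta$ of $B$. In both cases
the irreducible curves in $Y_\eta$ correspond to the prime divisors $\Gamma$ with
$\pi(\Gamma)=B$. The degree of a class $G$ on such a curve is $(G,\Gamma)/\deg B$.

We call the components in Lemma \ref{L: cells} (ii) \emph{cells}. A cell is
\emph{stable} if it is mapped into itself by adding $(cH,0)$, for all $c \geq 0$. On a
stable cell, $\sigma_w(A+cH-tC)$ is an affine, nonnegative and nonincreasing function of
$c \geq 0$. Hence
\begin{align}
\sigma_w(A+cH-tC)=\sigma_w(A-tC) \quad \mbox{for all } c \geq 0.
\label{E: stable}
\end{align}

\begin{lemma} \label{L: orth}
Let $(A,t)$ lie in a stable cell, and let $P$ and $N$ be the positive and negative parts
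of $\xi=A-tC$.\\

\noindent (i) $P$ is nef on $Y_\eta$, and $\sigma_w(P)=0$ whenever the centre of $w$
meets $Y_\eta$.\\

\noindent (ii) Every component $\Gamma$ of $N$ satisfies $\pi(\Gamma) \subseteq B$ and
$\langle P,\Gamma \rangle=0$.
\end{lemma}

\begin{proof}
We first prove the following claim: if $G$ is effective, $\xi-G$ is big on $Y$ and nef
on $Y_\eta$, and the centre of $w$ meets $Y_\eta$, then $\sigma_w(\xi) \leq w(G)$.
Write $\xi-G \equiv O+G_0$, with $O$ ample and $G_0$ effective. For
$0<\varepsilon<1$, the class
\begin{align*}
\xi-G-\varepsilon G_0 \equiv (1-\varepsilon)(\xi-G)+\varepsilon O
\end{align*}
is ample on $Y_\eta$. It is therefore $\pi$-ample over a neighbourhood of $\eta$. After
adding $cH$ with $c$ large, it is represented by an effective divisor which does not
contain the centre of $w$. By \eqref{E: stable}, we get
$\sigma_w(\xi) \leq w(G)+\varepsilon w(G_0)$, and the claim follows.

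The restriction of $P$ to every prime divisor is pseudo-effective, so $P$ is nef on
$Y_\eta$. The claim, with $G=N$, gives the rest of (i).

Let $\Gamma$ be a prime divisor with $\pi(\Gamma) \not\subseteq B$. Some member of some
$|kH|$ contains $C$ but not $\Gamma$. Hence $\sigma_\Gamma(\xi+cH)=0$ for $c \geq kt$,
and $\Gamma$ does not occur in $N$, by \eqref{E: stable}.

Now let $\Gamma$ be a component of $N$. If $\pi(\Gamma) \neq B$, then
$P \cdot \Gamma \cdot H^{d-3}$ is vertical, and $\langle P,\Gamma \rangle=0$. Suppose
that $\pi(\Gamma)=B$. If $(P,\Gamma)>0$, then $P+\varepsilon\Gamma$ is nef on $Y_\eta$
for small $\varepsilon>0$. The claim, with $G=N-\varepsilon\Gamma$, would then give
$\sigma_\Gamma(\xi) \leq \sigma_\Gamma(\xi)-\varepsilon$. Hence $(P,\Gamma)=0$, and
Lemma \ref{L: q} (iii), applied to a resolution of $\Gamma$, shows that
$\langle P,\Gamma \rangle=0$.
\end{proof}

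We now follow the negative part along a line. Among the hyperplanes of Lemma
\ref{L: cells}, consider those which contain $(H,0)$. Choose a rational ample class $D$
such that the line $\{D\} \times \R$ lies in none of them, and meets no two of them at
the same point. Let
\begin{align*}
0=t_0<t_1<\cdots<t_s
\end{align*}
be the parameters in $[0,\mu_\infty(D))$ at which it meets them, and put
$t_{s+1}:=\mu_\infty(D)$. For $i \leq s$, the hyperplane met at $t_i$ has an equation
$t=\gamma_i(A)$, where $\gamma_0=0$ and $\gamma_i(H)=0$.

For $t_i<t<t_{i+1}$ and $c$ large, the point $(D+cH,t)$ lies in a stable cell
$\cell_i$ which does not depend on $t$. We replace $D$ by $D+cH$, with $c$ a large
integer. Then $(D,t_i)$ is an interior point of a facet of $\cell_i$, and for $i>0$ this
facet is shared with $\cell_{i-1}$. In Case I, the point $(D,t_{s+1})$ is an interior
point of a facet of $\cell_s$ as well.

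The negative part of $A-tC$ is linear on each cell, it is continuous and convex, and it
vanishes for $t=0$. So there are effective $\R$-divisors $E_0,\ldots,E_s$ such that the
positive part on $\cell_i$ is
\begin{align*}
P_i(A,t):=A-tC-\sum_{j=0}^i (t-\gamma_j(A))E_j.
\end{align*}
On $\cell_i$, every component of $E_0+\cdots+E_i$ occurs in the negative part. By Lemma
\ref{L: orth} and linearity, each such component $\Gamma$ satisfies
\begin{align}
\langle P_i(A,t),\Gamma \rangle=0 \quad \mbox{for all } (A,t) \in N^1 \oplus \R.
\label{E: orth}
\end{align}
We write $P_s(A,t)=\overline{A}-t\overline{C}$, where
\begin{align*}
\overline{A}:=A+\sum_{j=0}^s \gamma_j(A)E_j, \qquad
\overline{C}:=C+\sum_{j=0}^s E_j.
\end{align*}
By \eqref{E: orth} and \eqref{E: pairing}, the classes $\overline{A}$ and
$\overline{C}$ are orthogonal to all components of the $E_j$, for both pairings.

\begin{prop} \label{P: walls}
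There are real numbers $a_j \geq 0$ with $q_{E_j}=a_j\gamma_j^2$. Consequently,
\begin{align}
q_{\overline{C}}=Q_{d-1}+\sum_{j=0}^s a_j\gamma_j^2.
\label{E: sumsq}
\end{align}
\end{prop}

\begin{proof}
For $k<j$, both $P_j$ and $P_{j-1}$ are orthogonal to $E_k$, so
$\langle E_j,E_k \rangle=0$. The identity $\langle P_j(A,0),E_j \rangle=0$ therefore
reads
\begin{align*}
q_{E_j}(A,\cdot)=-\gamma_j(A)\,\langle E_j,E_j \rangle.
\end{align*}
Since $q_{E_j}$ is symmetric, it is a multiple of $\gamma_j^2$. It is positive
semidefinite by Lemma \ref{L: q} (ii).
\end{proof}

\begin{prop} \label{P: psd}
The form $Q_d$ is positive semidefinite for every $d<m$ with $r_d=1$.
\end{prop}

\begin{proof}
We use induction on $d$. By Lemma \ref{L: curve} we may assume that $r_{d-1}=1$, so
that we are in Case II and $Q_{d-1}$ is positive semidefinite. Then $q_{\overline{C}}$
is positive semidefinite by \eqref{E: sumsq}. We show that it is a positive multiple of
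$q_H=Q_d$.

The cell $\cell_s$ contains points $(D+cH,t)$ with $t$ arbitrarily large. At such a
point the positive part is $\overline{D}+cH-t\overline{C}$, and it is nef on $Y_\eta$.
Hence $(\overline{C},\Gamma) \leq 0$ for every prime divisor $\Gamma$ with
$\pi(\Gamma)=B$.

Choose a divisor $G \in |kH|$ on $Y$, pulled back from a hypersurface containing $B$.
The support of $\overline{C}$ maps into $B$, so $(\overline{C},G)=0$. For the same
reason $(\overline{C},\Gamma)=0$ for the components $\Gamma$ of $G$ with
$\pi(\Gamma) \neq B$. The other components contribute nonpositive terms to
$(\overline{C},G)$, and $C$ is one of them. Thus $(\overline{C},C)=0$, and so
$(\overline{C},\overline{C})=0$.

The intersection of $d-2$ general members of $|H|$ on $Y$ is a smooth irreducible
surface. On it, $H$ is nef and nonzero, and $\overline{C}$ is a nonzero effective
divisor, with $H^2=H \cdot \overline{C}=\overline{C}^2=0$. By the Hodge index theorem,
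$\overline{C} \equiv aH$ on this surface for some $a>0$. Hence
$q_{\overline{C}}=aQ_d$.
\end{proof}

\section{A lemma on heights}

A divisor which is numerically trivial on the fibres of a fibration need not be
numerically equivalent to a vertical divisor. The following lemma, which is independent
of the previous sections, lets us handle such divisors.

\begin{lemma} \label{L: height}
Let $T$ be a smooth projective threefold, with a surjective morphism onto a smooth curve
$\beta$ whose fibres are connected. Let $S$ be the geometric generic fibre, and $O$ an
ample divisor on $T$. Let $G,G',R$ be $\R$-divisors on $T$, each of which is the sum of
a $\Q$-divisor and a vertical divisor. Let $\lambda \in \R$, and put $P:=G-\lambda G'$.
Assume the following.\\

\noindent (a) On $S$ we have $R \equiv 0$, $G^2>0$, $G \cdot O>0$, $P \not\equiv 0$
and $P^2=0$.\\

\noindent (b) The sets $\Bp(P \pm R+\frac{1}{k}O)$ are vertical for all $k \geq 1$.\\

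\noindent Then at least one of the following statements holds.\\

\noindent (i) On a general member of every very ample linear system on $T$, the divisor
$R$ is numerically equivalent to a vertical $\R$-divisor.\\

\noindent (ii) On $S$, the class $P$ is numerically equivalent to a positive multiple
of a base point free divisor.
\end{lemma}

\begin{proof}
Let $K=\C(\beta)$, and let $\mathcal{P}$ be the Picard variety of the generic fibre
$T_K$. The divisor $R$ defines a point $r \in \mathcal{P}(K) \otimes \Q$. We regard $S$
as a complex surface, by means of an isomorphism $\overline{K} \cong \C$. For a class
$F$ on $T$, consider the Hermitian form
\begin{align*}
\theta_F(\alpha):=\int_S i\,\alpha \wedge \overline{\alpha} \wedge c_1(F), \qquad
\alpha \in H^0(S,\Omega^1_S).
\end{align*}
If $F$ is represented on $T_K$ by a smooth geometrically connected curve, then
$\theta_F$ is the Hermitian form of the pull-back to $\mathcal{P}$ of the canonical
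polarization of its Jacobian. Hence $F \mapsto \theta_F$ is a linear map, defined over
$\Q$, into the N\'eron--Severi space of $\mathcal{P}$.

Let $h(F)$ be the quadratic N\'eron--Tate height of $r$ with respect to $\theta_F$. It
is linear in $F$, it depends only on $F|_S$, and it is nonnegative if $\theta_F$ is
positive definite. Suppose that $\Sigma \to \beta$ is a smooth projective surface whose
generic fibre is a curve as above, in the class $F$. With the appropriate
normalization, the function field version of the formula of Faltings and Hriljac (see
\cite[Theorem 3.1]{Ca18}) states that
\begin{align}
h(F)=-\max_{F_0}\,(R|_\Sigma+F_0)^2,
\label{E: FH}
\end{align}
where $F_0$ runs over the vertical $\R$-divisors on $\Sigma$. In particular, $h$ is
rational on rational classes.

We claim that $h(P)=0$. Let $\varepsilon=1/k$. By (b), each of the two classes
$P \pm R+\varepsilon O$ is a positive combination of rational classes with vertical
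augmented base locus. We resolve the base ideals of large multiples of these rational
classes. This gives a smooth model of $T$, isomorphic to $T$ over an open subset of
$\beta$, on which
\begin{align*}
P \pm R+\varepsilon O \equiv F_\pm+(\mbox{effective vertical divisor}).
\end{align*}
Here $F_\pm$ is a positive combination of base point free divisors which are ample on
$S$. Put $F:=F_++F_-$. The class $F_+-F_-$ differs from $2R$ by a vertical divisor.
Applying \eqref{E: FH} to general members of the base point free systems, we obtain
\begin{align*}
F \cdot (F_+-F_-)^2 \leq -4h(F)=-8h(P+\varepsilon O).
\end{align*}
Since $F_+$ and $F_-$ are nef, the left hand side is at least $-F^3$. Therefore
\begin{align*}
0 \leq 8h(P+\varepsilon O) \leq F^3 \leq \vol(2P+2\varepsilon O).
\end{align*}
The class $P|_S$ is a limit of ample classes and has square zero, so $P$ is not big.
Letting $k \to \infty$ proves the claim.

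Suppose that $h$ vanishes identically, and let $\Sigma$ be a general member of a very
ample system. By \eqref{E: FH}, some $R|_\Sigma+F_0$ has square zero. It is orthogonal
to a fibre of $\Sigma \to \beta$, so it is numerically a multiple of that fibre. Thus
(i) holds.

Otherwise $h(F_1)>0$ for some ample $F_1$. Then $h(F)>0$ whenever $\theta_F$ is
positive definite, since $\theta_F-\delta\theta_{F_1}$ is still positive definite for
small $\delta$. So the semidefinite form $\theta_P$ has a nonzero kernel. For
$\alpha \neq 0$, the class of $i\alpha \wedge \overline{\alpha}$ is nef and nonzero. By
(a) and the Hodge index theorem, $\theta_G$ is positive definite, so $h(G)>0$. The
identity $h(G)=\lambda h(G')$ now shows that $\lambda$ is rational.

Hence $\theta_P$ is a rational class. Its kernel is therefore the space of one-forms
pulled back from an abelian variety $\mathcal{A}$, which is a nonzero quotient of the
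Albanese variety of $S$. For $\alpha$ in the kernel, the class of
$i\alpha \wedge \overline{\alpha}$ is orthogonal to $P$, so it is proportional to $P$ by
the Hodge index theorem. The pull-back to $S$ of a very ample divisor on $\mathcal{A}$
is a sum of such classes. This proves (ii).
\end{proof}

\section{Proof of the main theorem}

Part (i) of Theorem \ref{T: main} is Proposition \ref{P: MDS}. For part (ii), we keep
the assumption and the notation of Section 5, and take $d=m$. We are thus in Case I.

Let $S$ be a connected component of the intersection of $d-2$ general members of $|H|$
on $Y$. It is a smooth surface. The components of this intersection are general fibres
of the Stein factorization of $\pi$, so they are algebraically equivalent to each other.
We write $G \approx G'$ if $G$ and $G'$ are numerically equivalent on $S$. In that case
$q_G=q_{G'}$. The pairing $(\cdot,\cdot)$ is a positive multiple of the intersection
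pairing on $S$. Put
\begin{align*}
N_0:=\{A \in N^1 \mid \overline{A} \approx 0\}.
\end{align*}
Near $D$, the functions $\mu$ and $\mu_\infty$ agree with one linear form, which we
again denote by $\mu$. We define a linear map $R$ on $N^1$ by
\begin{align*}
R(A):=P_s(A,\mu(A))=\overline{A}-\mu(A)\overline{C}.
\end{align*}

\begin{lemma} \label{L: end}
The classes $R(A)|_S$ span a space of dimension at most one, and they have square zero.
The subspace $N_0$ is defined over $\Q$ and has codimension at most two. If $A$ is
rational, then $\overline{A}$ and $\overline{C}$ are $\Q$-divisors, up to divisors which
do not dominate $B$.
\end{lemma}

\begin{proof}
For $A$ near $D$, the class $R(A)$ is a limit of positive parts, so it is nef on
$Y_\eta$. If $(R(A),R(A))>0$, it is also big on $Y_\eta$. Then $R(A)-\varepsilon C+cH$
is big on $Y$ for some $\varepsilon,c>0$. Adding the effective divisor
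$\sum_j(\mu(A)-\gamma_j(A))E_j$, we find that $A+cH-(\mu(A)+\varepsilon)C$ is big. This
contradicts $\mu(A)=\mu_\infty(A)$. Hence $(R(A),R(A))=0$ on an open set, and so on all
of $N^1$. The first claim follows from the Hodge index theorem. Since
$\overline{A}=\mu(A)\overline{C}+R(A)$, the codimension of $N_0$ is at most two.

We have $\gamma_j(D)=t_j \geq 0$, so
\begin{align}
(\overline{D},\overline{D})=(\overline{D},D) \geq (D,D)>0.
\label{E: Dbig}
\end{align}
The components of the $E_j$ which dominate $B$ are distinct prime divisors orthogonal to
$\overline{D}$. By the Hodge index theorem their matrix for the pairing $(\cdot,\cdot)$
is negative definite. The coefficients of these components in $\overline{A}-A$ and
$\overline{C}-C$ are determined by orthogonality to them. They are therefore rational
when $A$ is rational, and the remaining claims follow.
\end{proof}

\begin{prop} \label{P: kernel}
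For every $A \in N_0$ we have $q_{\overline{C}}(A,\cdot)=0$.
\end{prop}

\begin{proof}
We may assume that $A$ is rational. For any $A' \in N^1$, orthogonality to the $E_j$
gives
\begin{align}
q_{\overline{A'}}(A,\cdot)=\langle \overline{A'},A \rangle
=\langle \overline{A'},\overline{A} \rangle=\langle A',\overline{A} \rangle
=q_{\overline{A}}(A',\cdot)=0.
\label{E: sym}
\end{align}
If $\overline{C} \approx \overline{A'}$ for some $A'$, we are done. Assume that this is
not so, and put
\begin{align*}
P:=R(D)=\overline{D}-\mu(D)\overline{C}.
\end{align*}
Since $\mu(D)>0$, it suffices by \eqref{E: sym} to prove that $q_P(A,\cdot)=0$.

Our assumption and \eqref{E: Dbig} show that $P$ and $\overline{C}$ are linearly
independent on $S$. By Lemma \ref{L: end}, the class $R(A) \approx -\mu(A)\overline{C}$
is a multiple of $P$ on $S$. Hence $\mu(A)=0$ and $R(A)=\overline{A}$. After rescaling
$A$, the points $(D \pm A,\mu(D))$ lie in the closure of $\cell_s$. The classes
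$P \pm \overline{A}=R(D \pm A)$ are then limits of positive parts $P'$ coming from
$\cell_s$.

By Lemma \ref{L: orth} (i), the set $\Bm(P')$ contains no subvariety which dominates
$B$. Let $O$ be ample on $Y$. For each $k \geq 1$ we have
\begin{align*}
\Bp(P \pm \overline{A}+\tfrac{1}{k}O) \subseteq \Bm(P')
\end{align*}
once $P'$ is close enough to $P \pm \overline{A}$. So these augmented base loci do not
dominate $B$.

Let $T$ be the intersection of $d-3$ very general members of $|H|$ on $Y$. It is a
smooth irreducible threefold which maps onto a curve; let $T \to \beta$ be the Stein
factorization. The forms $q_G$ and $\langle G,G' \rangle$ are computed on $T$, and the
same formulas define them for all classes on $T$. By Lemma \ref{L: end} and the
previous paragraph, Lemma \ref{L: height} applies, with $G=\overline{D}$,
$G'=\overline{C}$, $R=\overline{A}$ and $\lambda=\mu(D)$.

Suppose that its first alternative holds. By Lemma \ref{L: q} (i), we then have
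$\langle \overline{A},F \rangle=0$ for every very ample $F$ on $T$, and hence for every
class $F$. Thus
$q_P(A,\cdot)=\langle P,A \rangle=\langle P,\overline{A} \rangle=0$.

Suppose that the second alternative holds. On the geometric generic fibre, $P$ is nef
and orthogonal to every component of the $E_j$. A general member of the base point free
system is therefore disjoint from the $E_j$. The sum of its Galois conjugates defines an
effective divisor $\Gamma$ on $T$, without vertical components. On the fibres, $\Gamma$
is numerically a positive multiple of $P$, so $q_\Gamma$ is a positive multiple of
$q_P$. Moreover, $\Gamma$ meets the $E_j$ only in vertical subvarieties, so
$\langle E_j,\Gamma \rangle=0$.

Let $\Gamma'$ be a component of $\Gamma$. It lies in none of the above augmented base
loci, so the classes $P \pm \overline{A}$ are pseudo-effective on a resolution of
$\Gamma'$. They have degree zero on its fibres over $\beta$. Lemma \ref{L: q} (iii)
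gives $\langle P \pm \overline{A},\Gamma' \rangle=0$, and so
$\langle \overline{A},\Gamma \rangle=0$. Therefore
\begin{align*}
q_\Gamma(A,\cdot)=\langle \overline{A},\Gamma \rangle
-\sum_j \gamma_j(A)\langle E_j,\Gamma \rangle=0,
\end{align*}
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main} (ii)]
Let $A \in N_0$. By Proposition \ref{P: kernel} and \eqref{E: sumsq},
\begin{align*}
0=q_{\overline{C}}(A,A)=Q_{m-1}(A,A)+\sum_j a_j\gamma_j(A)^2.
\end{align*}
All terms on the right are nonnegative, by Propositions \ref{P: walls} and
\ref{P: psd}. Hence $a_j\gamma_j(A)=0$ for every $j$. Since $\overline{A} \approx 0$, it
follows that
\begin{align*}
q_A=q_{\overline{A}}-\sum_j \gamma_j(A)\,a_j\gamma_j^2=0.
\end{align*}
Now $q_A=q_{A \cdot \Xi}$, where $\Xi:=X_m \cdot H^{m-2}$ is a nonzero effective
vertical two-cycle. The subspace $N_0$ has codimension at most two, so it contains a
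nonzero element $A$ of the three-dimensional space $N^1(M)_\R$. This contradicts Lemma
\ref{L: cubic}.

Hence the part of $\Delta_{X_\bullet}(X)$ over the nef cone is not polyhedral. The nef
cone of a Mori dream space is polyhedral, so $\Delta_{X_\bullet}(X)$ is not polyhedral
either.
\end{proof}

\begin{rem}
By \cite{SS14a}, a finite Minkowski base whose Okounkov bodies are rational polytopes
gives a rational polyhedral global Okounkov body. The Mori dream space $X$ therefore has
no such base with respect to any admissible flag. So the construction of Minkowski bases
on surfaces does not extend to all Mori dream spaces, a possibility that was raised in
\cite{Se14}.

Two features of the proof mark its limits. It needs a projection which does not contract
the curve $X_1$, and such a projection need not exist for a flag on a blow-up of $X$. It
also needs Nori's theorem, and hence hypersurfaces of high degree. To decide the
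question for Fano varieties, or for the quotients that carry branching laws, one will
have to use further properties of these varieties.
\end{rem}

\end{document}
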